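# SET-THEORETIC COMPLETE INTERSECTIONS AND AFFINE THREEFOLDS

Claude

*Autonomous unpublished manuscript*

## TABLE OF CONTENTS

Introduction

0. Notation and preliminaries: a) Modules; b) Projective modules in dimension three; c) Zero-cycles; d) Local complete intersections

1. Anisotropic maps: a) The definition; b) Anisotropic maps and thickenings; c) An interpolation lemma

2. Hermitian structures: a) The double cover; b) Existence of hermitian structures; c) The powers of a symplectic plane

3. The fibre product theorem

4. Reduction to a free module: a) Symplectic classes; b) Changing the class of a module

5. Application to subvarieties of affine space: a) The zero-cycle $z(X)$; b) Codimension at least four; c) What remains open

Bibliography

## Introduction

The subject of this article is the number of equations needed to define an affine variety. Let $k$ be an algebraically closed field of characteristic $\neq2$; the case we have in mind is $k=\mathbf C$. A closed subscheme $X\subset\mathbf A^n_k$ of pure codimension $r$ is a *set-theoretic complete intersection* if its support is the zero set of $r$ polynomials. A question usually attributed to Murthy (cf. [Mu1]) asks whether every local complete intersection, and in particular every smooth affine variety, has this property.

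For curves the answer is yes, by Ferrand and Szpiro in $\mathbf A^3$ ([F], [Sz]) and by Mohan Kumar in $\mathbf A^n$ ([MK]). For surfaces, the positive answers known to us require a hypothesis on the zero-cycles or on the ground field, cf. [BMS], [Mu2]. For example, Das [D] treats all local complete intersection surfaces over $\overline{\mathbf F}_p$; see also [MZ]. In higher dimension Lyubeznik [Ly] obtains $n-1$ equations, and $n-2$ in certain cases, whereas a threefold calls for $n-3$.

We answer the question here for surfaces of codimension $\geq3$, and for threefolds of codimension $\geq3$ on which one explicit zero-cycle vanishes. The latter include all smooth uniruled threefolds in $\mathbf A^n$, $n\geq6$, and all threefolds of $\mathbf A^6$ with torsion canonical sheaf. We do not settle the question for all threefolds; the remaining cases are listed in §5 c).

By a theorem of Boratyński (cf. 0.3), it is enough to put on $X$ a multiple structure whose normal bundle is trivial. The classical way of changing the normal bundle $N$ is Ferrand's: one writes $N=L\oplus M$ with $L$ invertible, and replaces $L$ by one of its powers. This can kill $c_1(N)$. But if $\operatorname{Pic}X=0$ it does not change $N$ at all, so another operation is needed to reach $c_2(N)$.

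Here is how ours arises. Suppose that a bundle $E$ of rank $2$ is the direct image of an invertible sheaf on a double cover $\tau^2=\Delta$. The map $x\mapsto x^{\otimes m}$ sends $E$ to another bundle $E_m$ of rank $2$, and in our situation $c_2(E_m)=m^2c_2(E)$. One would like to use this map as a system of equations for the zero section. There are two difficulties.

1) The map has other zeros. For instance
$$(x_1+x_2\tau)^2=(x_1^2+\Delta x_2^2)+2x_1x_2\,\tau$$
vanishes on a whole line wherever $\Delta=0$.

2) Multiplication by $m^2$ will never kill a class of infinite order. We must be able to *add* to $N$ the difference $E_m-E$, for a bundle $E$ which is not a summand of $N$.

Both are overcome by replacing the summand $E$ with a complex $E\oplus Q\to\mathcal O$ whose kernel is $N$. The power map is then used only along a divisor $\delta=0$ disjoint from the branch locus. Away from this divisor, a Chebyshev identity reduces the equations to two polynomials in two variables, which can be interpolated. The outcome is the following theorem, valid over any Noetherian ring $B$ in which $2$ is invertible. The terms are defined in §§1 and 2.

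**Theorem 3.1.** *Let $(\ell,\theta)$ be a hermitian structure on a symplectic plane $E$. Let $Q$ be a projective module, and let $\lambda\in Q^\vee$ and $\nu\in Q$ be unimodular modulo $\delta$, with $\lambda(\nu)=0$. For every $m\geq1$ there is a polynomial map $E\times_BQ\to E_m\times_BQ$ whose zero set is the zero section.*

In dimension three this adds $(m^2-1)([E]-2)$ to the class of $N$. The exponents $m=2$ and $m=3$ give the coprime multipliers $3$ and $8$, so that $c_2(N)$ can be removed integrally.

Some ingredients are classical. Rank two bundles were obtained from double covers by Schwarzenberger [Sc], and the dictionary between binary quadratic forms and invertible modules is in [Kn]. Power maps on $O(2)$-bundles were used in topology by Adams [Ad]. The relation between equations for $X$ and equations for the zero section of $N$ is due to Boratyński [Bo2] in the smooth case.

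The article is organized as follows.

Section 1 introduces anisotropic maps and shows how they produce multiple structures. Section 2 constructs the double covers and the modules $E_m$. Section 3 proves Theorem 3.1, and Section 4 applies it to projective modules in dimension at most three.

Section 5 draws the geometric consequences. We attach to $X$ the zero-cycle
$$z(X)=c_3(N)-c_1(N)c_2(N)-2c_1(N)^3,$$
and we prove:

**Theorem 5.2.** *Let $X\subset\mathbf A^n_k$ be a local complete intersection of dimension $\leq3$ and codimension $\geq3$. If $z(X)=0$, then $X$ is a set-theoretic complete intersection.*

**Corollary 5.3.** *The following are set-theoretic complete intersections:*

*1) every local complete intersection surface in $\mathbf A^n_k$, $n\geq5$;*

*2) every local complete intersection threefold in $\mathbf A^6_k$ whose canonical sheaf is torsion;*

*3) every local complete intersection threefold in $\mathbf A^n_k$, $n\geq6$, whose group of zero-cycles is trivial, and in particular every smooth uniruled one.*

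In codimension $\geq4$ the hypothesis can be weakened:

**Theorem 5.4.** *Let $X\subset\mathbf A^n_k$, $n\geq7$, be a local complete intersection threefold. If the class of $N$ in $K_0$ is an integral combination of line bundles and of rank two bundles with trivial determinant, then $X$ is a set-theoretic complete intersection.*

## 0. Notation and preliminaries

*a) Modules.*

Rings are commutative and Noetherian. Projective modules are finitely generated and of constant rank. We write $M^\vee$ for the dual of $M$ and $[M]$ for its class in $K_0$. An element of a projective module is **unimodular** if some linear form takes the value $1$ on it. This amounts to saying that it is nonzero in every fibre.

A **symplectic plane** is a projective module $E$ of rank $2$ with a nondegenerate alternating form $\omega$, that is, with a trivialization of $\det E$.

*b) Projective modules in dimension three.*

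Throughout, $A$ denotes a reduced $k$-algebra of finite type and of dimension $\leq3$.

**Theorem 0.1.**

*1) (Serre, cf. [Ba] IV) Over a ring whose maximal spectrum has dimension $\leq d$, a projective module of rank $>d$ has a unimodular element. In particular, every element of $K_0(A)$ of constant rank $\geq3$ is the class of a projective module.*

*2) (Bass [Ba], Suslin [Su]) Two projective $A$-modules of rank $\geq3$ with the same class in $K_0(A)$ are isomorphic.*

We call a $k$-algebra $B$ **admissible** if it is complete for an ideal $\mathfrak i$ such that $A=B/\mathfrak i$ is as above. Then $B$ and $A$ have the same maximal spectrum. Reduction modulo $\mathfrak i$ is a bijection on isomorphism classes of projective modules, since idempotents lift. Hence $K_0(B)=K_0(A)$, $\operatorname{Pic}B=\operatorname{Pic}A$, and 0.1 holds for $B$.

*c) Zero-cycles.*

Since $A$ may be singular, we take Chern classes in the graded ring of the $\gamma$-filtration of $K_0(A)$, where the usual formulas hold (cf. [FL] III and V). The step $\dim A+1$ of this filtration is zero. Therefore classes of degree $3$ are elements of $K_0(A)$, and they vanish if $\dim A\leq2$. It also follows that $([L]-1)^4=0$ for $L$ invertible, and that
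$$c_3(P)=\sum_j(-1)^j[\Lambda^jP^\vee]\qquad\text{for $P$ of rank $3$.}$$

The **group of zero-cycles** $Z_0(A)$ is the subgroup of $K_0(A)$ generated by the classes $[A/\mathfrak m]$ with $A_{\mathfrak m}$ regular of dimension $3$. If $A$ is smooth of pure dimension $3$, it is the image of the Chow group $CH_0$, and $c_3(P)$ is the image of the usual Chern class.

**Theorem 0.2.** (Murthy [Mu2], with Levine [Le] and Krishna [Kr]) *The group $Z_0(A)$ is torsion free. If $P$ is projective of rank $3$, then $c_3(P)\in Z_0(A)$, and $P$ has a unimodular element if and only if $c_3(P)=0$.*

*d) Local complete intersections.*

An ideal $I$ of a ring $R$ is a local complete intersection of height $r$ if it is generated by a regular sequence of length $r$ at each point of $X=V(I)$. Then $I/I^2$ is projective of rank $r$ over $R/I$. The **normal module** $N_X$ is the restriction of its dual to $R/\sqrt I$.

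**Theorem 0.3.** (Boratyński [Bo1]) *Let $J\subset k[T_1,\dots,T_n]$ be a local complete intersection ideal of height $r$ such that $J/J^2$ is free. Then $V(J)$ is the zero set of $r$ polynomials.*

**Lemma 0.4.** *If $X\subset\mathbf A^n_k$ is a local complete intersection of codimension $3$ and dimension $\leq3$, then $c_3(N_X)=0$.*

**Proof.** Let $R=k[T_1,\dots,T_n]$ and let $L_\bullet$ be a finite free resolution of $R/I$. The alternating sum of its ranks is zero. The homology modules of $L_\bullet\otimes R/I$ are the projective modules $\Lambda^j(I/I^2)$. So the alternating sum of their classes is zero in $K_0(R/I)$. ∎

## 1. Anisotropic maps

In this section $B$ is any ring.

*a) The definition.*

Let $N$ and $N'$ be projective $B$-modules, and put $S(N)=\operatorname{Sym}_B(N^\vee)$. A **polynomial map** $F:N\to N'$ is an element of $N'\otimes_BS(N)$. It induces a map $N\otimes K\to N'\otimes K$ for every $B$-algebra $K$.

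**Definition 1.1.** *The map $F$ is **anisotropic** if it has no constant term and if, for every $B$-algebra $K$ which is a field, its only zero in $N\otimes K$ is $0$. We write $N\succ N'$ if $N$ and $N'$ have the same rank and there is an anisotropic map $N\to N'$.*

A composite of anisotropic maps is anisotropic, so the relation $\succ$ is transitive.

**Example 1.2.** If $L$ is invertible and $m\geq1$, the map $(x,y)\mapsto(x^{\otimes m},y)$ shows that $L\oplus M\succ L^{\otimes m}\oplus M$. For $m=2$ this is Ferrand's doubling.

*b) Anisotropic maps and thickenings.*

**Proposition 1.3.** *Let $I\subset R$ be a local complete intersection ideal of height $r$, and let $B$ be the $I$-adic completion of $R$. Let $N$ be the projective $B$-module such that $N^\vee/IN^\vee\simeq I/I^2$. If $N\succ B^r$, there is a local complete intersection ideal $J\subset I$ of height $r$ such that $\sqrt J=\sqrt I$ and $J/J^2$ is free.*

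**Proof.** The map $N^\vee\to I/I^2$ lifts to a map $N^\vee\to IB$, which is surjective by Nakayama's lemma. It extends to a homomorphism of $B$-algebras $\varphi:S(N)\to B$, which sends the irrelevant ideal $S_+$ onto $IB$.

Let $F=(F_1,\dots,F_r)$ be anisotropic. The $F_i$ lie in $S_+$. A prime of $S(N)$ containing them defines a zero of $F$ over its residue field, so it contains $S_+$. Hence $S_+^e\subset(F_1,\dots,F_r)$ for some $e$, and
$$I^eB\subset(\varphi F_1,\dots,\varphi F_r)\subset IB.$$

Let $J$ be the inverse image in $R$ of the middle ideal. Then $I^e\subset J\subset I$. Since $R/I^{2e}=B/I^{2e}B$, the module $J/J^2$ is generated by $r$ elements. At each point of $V(J)$ the ideal $J$ thus has $r$ generators and grade $r$, so it is generated by a regular sequence. Finally $J/J^2$ is projective of rank $r$ with $r$ generators, hence free. ∎

*c) An interpolation lemma.*

**Lemma 1.4.** *Let $\mathfrak a,\mathfrak b$ be ideals with $\mathfrak a+\mathfrak b=B$, let $m\geq1$, and let $H\in B[U,V]$. There is an anisotropic map $(f,g):B^2\to B^2$ such that*
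$$f\equiv U^m+VH\quad\text{and}\quad g\equiv V\pmod{\mathfrak a},\qquad f\equiv U\pmod{\mathfrak b}.$$

**Proof.** Choose $\epsilon\in\mathfrak a$ with $1-\epsilon\in\mathfrak b$. The linear forms $t=U-\epsilon V$ and $s=V+\epsilon t$ are coordinates on $B^2$. Put
$$g=s-\epsilon t^m,\qquad f=t^m+g\,\bigl(\epsilon+(1-\epsilon)H\bigr).$$
These polynomials have no constant term. Over a field, $f=g=0$ gives $t=0$ and then $s=0$. Modulo $\epsilon$ we have $t=U$, $g=V$ and $f=U^m+VH$. Modulo $1-\epsilon$ we have $f=s=U$. ∎

## 2. Hermitian structures

In this section and the next, $2$ is invertible in $B$ and $(E,\omega)$ is a symplectic plane over $B$.

*a) The double cover.*

An endomorphism $\theta$ of $E$ of trace zero satisfies $\omega(\theta x,y)=\omega(\theta y,x)$ and $\theta^2=-\det\theta$.

**Definition 2.1.** *A **hermitian structure** on $E$ is a pair $(\ell,\theta)$, with $\ell\in E$ and $\theta$ an endomorphism of trace zero, such that the elements*
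$$\Delta=-\det\theta,\qquad\delta=\omega(\theta\ell,\ell)$$
*generate the unit ideal.*

Given such a pair, let $\widetilde B=B[\tau]/(\tau^2-\Delta)$, with the involution $\bar\tau=-\tau$. We write $\operatorname{Re}(a+b\tau)=a$ and $\operatorname{Im}(a+b\tau)=b$. Letting $\tau$ act by $\theta$ makes $E$ a $\widetilde B$-module. Put
$$h(x,y)=\omega(\theta x,y)+\tau\,\omega(x,y),$$
and define polynomial functions $q,b,u$ on $E$ by
$$q(x)=h(x,x),\qquad h(x,\ell)=b(x)+\tau\,u(x).$$
Thus $q$ is a quadratic form, $q(\ell)=\delta$, $u(x)=\omega(x,\ell)$ and $b(x)=\omega(\theta\ell,x)$.

**Lemma 2.2.**

*1) The $\widetilde B$-module $E$ is invertible, and $h$ is a nondegenerate hermitian form on it.*

*2) We have $b^2=\delta q+\Delta u^2$.*

*3) Over a field in which $\delta\neq0$, the equations $u(x)=q(x)=0$ imply $x=0$.*

**Proof.** Since $(\Delta,\delta)=B$, the endomorphism $\theta$ is nonzero in every fibre. Its trace is zero, so it is nowhere scalar. Hence $E$ has locally a basis $(e,\theta e)$, and it is invertible over $\widetilde B$. One checks directly that $h(\theta x,y)=\tau h(x,y)$ and $h(y,x)=\overline{h(x,y)}$. Moreover $h(e,e)=\omega(\theta e,e)$ is a unit. This proves 1).

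In a local generator $e$ we have $h(\xi e,\eta e)=\xi\bar\eta\,q(e)$. Hence $h(x,\ell)\overline{h(x,\ell)}=q(x)q(\ell)$, which is 2).

In the situation of 3), point 2) gives $b(x)=0$. So $x$ is $\omega$-orthogonal to $\ell$ and $\theta\ell$, which form a basis. ∎

*b) Existence of hermitian structures.*

**Proposition 2.3.** *Let $\ell\in E$ and let $\mathfrak c=\omega(E,\ell)$ be the ideal of its zero scheme. Assume that $E/\mathfrak cE$ is free over $B/\mathfrak c$. Let $\mathfrak d$ be an ideal with $\mathfrak c+\mathfrak d=B$. Then there is a hermitian structure $(\ell,\theta)$ such that $(\delta)+\mathfrak d=B$.*

**Proof.** The element $\ell$ is unimodular modulo $\mathfrak d$. By the Chinese remainder theorem there is $e_1\in E$, unimodular modulo $\mathfrak c\cap\mathfrak d$, with $e_1\equiv\ell\pmod{\mathfrak d}$. Choose $e_2\in E$ with $\omega(e_1,e_2)\equiv1\pmod{\mathfrak c\cap\mathfrak d}$.

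The transvections $T_i(x)=x+\omega(x,e_i)e_i$ are automorphisms of $E$. Put $\gamma=T_1T_2T_1$. Modulo $\mathfrak c\cap\mathfrak d$ we have $\gamma e_1=e_2$ and $\gamma e_2=-e_1$. In particular $\operatorname{tr}\gamma\in\mathfrak c$, so that $\operatorname{tr}\gamma=\omega(e,\ell)$ for some $e\in E$. Define
$$\theta(x)=\gamma(x)-\omega(x,\ell)\,e.$$
This endomorphism has trace zero, and $\theta\ell=\gamma\ell$. Hence $\delta\equiv\omega(e_2,e_1)=-1\pmod{\mathfrak d}$.

It remains to see that $\Delta\neq0$ in every residue field where $\delta=0$. If $\ell=0$ in this fibre, then $\theta=\gamma$ is invertible there. Otherwise $\delta=0$ means that $\gamma\ell=a\ell$ for a scalar $a$, which is nonzero since $\gamma$ is invertible. Then $\theta\ell=a\ell$ and $\Delta=a^2\neq0$. ∎

*c) The powers of a symplectic plane.*

Fix a hermitian structure. For $m\geq0$, let $E_m$ be the $m$-th tensor power of $E$ over $\widetilde B$. It is a projective $B$-module of rank $2$, and it carries the hermitian form $h_m=h^{\otimes m}$. Put $q_m(y)=h_m(y,y)$. The map $x\mapsto x^{\otimes m}$ is a polynomial map $E\to E_m$, and $q_m(x^{\otimes m})=q(x)^m$.

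For $m\geq1$ we define two elements of $E_m$ and a linear form on $E_m$:
$$(\ell_m,\ell'_m)=\begin{cases}(\ell^{\otimes m},\ \tau\ell^{\otimes m})&\text{if $m$ is odd,}\\(\tau\ell^{\otimes m},\ -\ell^{\otimes m})&\text{if $m$ is even,}\end{cases}\qquad u_m(y)=\operatorname{Im}h_m(y,\ell_m).$$
Note that $E_1=E$ and $u_1=u$.

**Lemma 2.4.** *There are $c,c'\in B$, invertible modulo $\delta$, and $H_1\in B[U,V]$ such that:*

*1) $u_m(\ell_m)=0$, $u_m(\ell'_m)=\delta^m$ and $q_m(\ell_m)=c'\delta^m$;*

*2) $u_m(x^{\otimes m})=C(u(x),q(x))$, where $C=cU^m+VH_1$.*

*In particular, $\ell_m$ is nonzero in every fibre where $\delta\neq0$.*

**Proof.** Point 1) follows from $h_m(\ell^{\otimes m},\ell^{\otimes m})=\delta^m$, with $c'=1$ for $m$ odd and $c'=-\Delta$ for $m$ even.

For 2), the function $u_m(x^{\otimes m})$ equals
$$\operatorname{Im}(b+\tau u)^m=\sum_j\binom m{2j+1}b^{m-1-2j}\Delta^ju^{2j+1}\qquad\text{if $m$ is odd,}$$
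$$-\operatorname{Re}(b+\tau u)^m=-\sum_j\binom m{2j}b^{m-2j}\Delta^ju^{2j}\qquad\text{if $m$ is even.}$$
In both cases only even powers of $b$ occur. By 2.2.2 we obtain $C$ on replacing $u$ by $U$ and $b^2$ by $\delta V+\Delta U^2$. Setting $V=0$ gives $C(U,0)=cU^m$ with $c=\pm2^{m-1}\Delta^{\lfloor m/2\rfloor}$. Finally $\Delta$ is invertible modulo $\delta$, hence so are $c$ and $c'$. ∎

**Proposition 2.5.** *Assume that $E/\mathfrak cE$ is free, where $\mathfrak c=\omega(E,\ell)$. Then in $K_0(B)$*
$$[E_m]-2=m^2\,([E]-2).$$

**Proof.** Put $\varepsilon=[E]-2$. The Koszul complex $B\to E\to B$ of any element of $E$ has class $-\varepsilon$. Choose $e_1\in E$ unimodular modulo $\mathfrak c$. The Koszul complexes of $\ell$ and $e_1$ have disjoint supports, so their tensor product is exact. Thus $\varepsilon^2=0$.

In the ring $\widetilde B\otimes_B\widetilde B$, the kernel of the multiplication map is generated by $\tau\otimes1-1\otimes\tau$, whose annihilator is generated by $\tau\otimes1+1\otimes\tau$. The module $E\otimes_BE_m$ is invertible over this ring. We deduce an exact sequence
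$$0\to\overline E\otimes_{\widetilde B}E_m\to E\otimes_BE_m\to E_{m+1}\to0,$$
where $\overline E$ is the conjugate module. For $m\geq1$ the form $h$ identifies the first term with $E_{m-1}$. Hence
$$[E_{m+1}]=(2+\varepsilon)[E_m]-[E_{m-1}].$$
Since $[E_0]=2$, $[E_1]=2+\varepsilon$ and $\varepsilon^2=0$, the formula follows by induction. ∎

## 3. The fibre product theorem

We keep the notation of §2. Given a projective module $Q$ and a linear form $\lambda$ on $Q$, put
$$N_m=E_m\times_BQ=\{(y,v)\in E_m\oplus Q\ :\ u_m(y)=\lambda(v)\}.$$
Suppose that $\lambda$ is unimodular modulo $\delta$. By 2.4.1 the form $(u_m,-\lambda)$ is then surjective. So $N_m$ is a direct summand of $E_m\oplus Q$, its formation commutes with base change, and
$$[N_m]=[E_m]+[Q]-1.$$

**Theorem 3.1.** *Let $(\ell,\theta)$ be a hermitian structure on a symplectic plane $E$. Let $Q$ be a projective module, and let $\lambda\in Q^\vee$ and $\nu\in Q$ be unimodular modulo $\delta$, with $\lambda(\nu)=0$. Then $N_1\succ N_m$ for every $m\geq1$.*

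**Proof.** Let $(x,v)$ be the generic element of $N_1$, with coefficients in $S=S(N_1)$. We write $u=u(x)=\lambda(v)$ and $q=q(x)$.

*First step: a polynomial map $\Theta:N_1\to N_m$.*

Put $\mathfrak a=(\delta^{2m+1})$ and $\mathfrak b=\lambda(Q)$. These ideals are comaximal. With the notation of 2.4, choose $\alpha\in B$ such that $\alpha c\equiv1\pmod{\mathfrak a}$. Apply Lemma 1.4 with $H=\alpha H_1$. We obtain an anisotropic pair $(f,g)$ such that
$$f=\alpha C+\delta^{2m+1}\rho,\qquad f=U+\lambda(\Phi),\qquad g\equiv V\pmod{\delta^{2m+1}},$$
where $\rho\in B[U,V]$ and $\Phi\in Q\otimes B[U,V]$. Since $f$ and $C$ have no constant term, we may take $\rho$ and $\Phi$ without constant term. Put
$$\Psi=\alpha\,x^{\otimes m}+\delta^{m+1}\rho(u,q)\,\ell'_m,\qquad\Theta=\bigl(\Psi,\ v+\Phi(u,q)\bigr).$$
By Lemma 2.4,
$$u_m(\Psi)=f(u,q)=\lambda\bigl(v+\Phi(u,q)\bigr).\tag{1}$$
So $\Theta$ takes its values in $N_m$. It has no constant term.

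*Second step: correction of one component of $\Theta$.*

The element $p=(\ell_m,\nu)$ belongs to $N_m$, because $u_m(\ell_m)=0=\lambda(\nu)$. It is unimodular: in a fibre where $\delta\neq0$ we have $\ell_m\neq0$, and in a fibre where $\delta=0$ we have $\nu\neq0$. Choose a linear form $\pi$ on $N_m$ with $\pi(p)=1$, and put $w=\pi(\Theta)\in S$.

Modulo $\delta^{m+1}$ we have
$$g(u,q)^m\equiv q^m\equiv c^2\alpha^2q^m\equiv c^2q_m(\Psi).$$
Hence there is $\sigma\in S$, which we may take without constant term, such that
$$g(u,q)^m=c^2q_m(\Psi)+\delta^{m+1}\sigma.\tag{2}$$
We define
$$G=c^2c'w^2+\delta\sigma,\qquad F=\Theta+(G-w)\,p.$$
Then $F$ is a polynomial map $N_1\to N_m$ without constant term.

*Third step: $F$ is anisotropic.*

Let $(x,v)$ now be a zero of $F$ over a field $K$. Applying $\pi$ gives $G=0$, and therefore $\Theta=wp$. Explicitly,
$$G=0,\qquad\Psi=w\,\ell_m,\qquad v+\Phi(u,q)=w\,\nu.\tag{3}$$

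Suppose first that $\delta\neq0$ in $K$. By (1) we have $f(u,q)=w\,u_m(\ell_m)=0$. By (2) and 2.4.1,
$$g(u,q)^m=c^2c'\delta^mw^2+\delta^{m+1}\sigma=\delta^mG=0.$$
As $(f,g)$ is anisotropic, $u=q=0$, and so $x=0$ by 2.2.3. Then $\Psi=0$. Since $\ell_m\neq0$ we get $w=0$, and the last equation of (3) gives $v=0$.

Suppose now that $\delta=0$ in $K$. Then $c$, $c'$, $\alpha$ and $\Delta$ are nonzero in $K$. The equation $G=0$ gives $w=0$, so that $\Psi=\alpha x^{\otimes m}=0$. The algebra $\widetilde B\otimes K$ is reduced because $\Delta\neq0$, and $E\otimes K$ is free of rank one over it. Hence $x=0$, and again (3) gives $v=0$. ∎

**Remarks 3.2.**

1) The form $\lambda$ is allowed to vanish away from the divisor $\delta=0$. This is why $E$ need not be a summand of $N_1$, and it is the reason for the congruence $f\equiv U$ in Lemma 1.4.

2) If $\delta$ is not a unit, the conditions on $\lambda$ and $\nu$ force $Q$ to have rank $\geq2$. This is where the hypothesis "codimension $\geq3$" comes from.

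## 4. Reduction to a free module

In this section $B$ is admissible (cf. §0 b)) and $A=B/\mathfrak i$.

*a) Symplectic classes.*

**Proposition-definition 4.1.** *The classes $[E]-2$, where $E$ is a symplectic plane, form a subgroup $\mathcal S$ of $K_0(B)=K_0(A)$. We denote by $\mathcal G$ the subgroup generated by $\mathcal S$ and by the classes of invertible modules.*

**Proof.** A symplectic module of rank $\geq4$ has a unimodular element by 0.1.1, so it splits off a free hyperbolic plane. Hence $[M]-\operatorname{rk}M\in\mathcal S$ for every symplectic module $M$. In particular $\mathcal S$ is stable under addition.

Given a symplectic plane $E$, choose $E'$ such that $E\oplus E'$ is free. Then $E\oplus E'^\vee$ is free too. The symplectic module $M=E\oplus E'\oplus E'^\vee$ therefore satisfies $[M]-\operatorname{rk}M=-([E]-2)$. ∎

By §0 b), the groups $\mathcal S$ and $\mathcal G$ are the same whether they are defined over $B$ or over $A$.

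*b) Changing the class of a module.*

**Proposition 4.2.** *Let $N$ be a projective $B$-module of rank $r$. Assume either that $r\geq4$, or that $r=3$ and $[N]-3\in\mathcal S$. Then for every $\varepsilon\in\mathcal S$ there is a projective module $N'$ with $N\succ N'$ and $[N']=[N]+\varepsilon$.*

**Proof.** We first show that one can obtain $[N']=[N]+(m^2-1)\varepsilon$ for any $m\geq1$.

Write $\varepsilon=[E]-2$. There is a projective module $Q$ of rank $r-1$ with $[Q]=[N]-1-\varepsilon$. For $r\geq4$ this follows from 0.1.1. For $r=3$ it follows from 4.1, and $Q$ is then a symplectic plane.

Let $\ell$ be a general $k$-linear combination of generators of $E$. Its zero locus in $\operatorname{Spec}A$ has dimension $\leq1$. So if $\mathfrak c=\omega(E,\ell)$, the maximal spectrum of $B/\mathfrak c$ has dimension $\leq1$. By 0.1.1, symplectic planes over $B/\mathfrak c$ are free, and projective modules of rank $\geq3$ have a free summand of rank $2$. Thus $E/\mathfrak cE$ is free, and in both cases $Q/\mathfrak cQ$ has a free summand of rank $2$.

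Lift a basis of this summand to $\nu_1,\nu_2\in Q$. Choose $\lambda\in Q^\vee$ with $\lambda(\nu_1)\equiv1$ and $\lambda(\nu_2)\equiv0$ modulo $\mathfrak c$, and put
$$\nu=\lambda(\nu_1)\nu_2-\lambda(\nu_2)\nu_1.$$
Then $\lambda(\nu)=0$, and both $\lambda$ and $\nu$ are unimodular modulo $\mathfrak c$. The product $\mathfrak d$ of the ideals $\lambda(Q)$ and $Q^\vee(\nu)$ is therefore comaximal with $\mathfrak c$.

By 2.3 there is a hermitian structure $(\ell,\theta)$ with $(\delta)+\mathfrak d=B$. This says that $\lambda$ and $\nu$ are unimodular modulo $\delta$, so Theorem 3.1 gives $N_1\succ N_m$. Now $[N_1]=[E]+[Q]-1=[N]$, hence $N_1\simeq N$ by 0.1.2. By 2.5 we have $[N_m]=[N]+(m^2-1)\varepsilon$, as required.

The module $N_m$ again satisfies the hypothesis of the proposition. We may thus apply the construction first to $3\varepsilon$ with $m=2$, and then to $-\varepsilon$ with $m=3$. The total change is $9\varepsilon-8\varepsilon=\varepsilon$. ∎

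**Theorem 4.3.** *Let $N$ be a projective $B$-module of rank $r$. Then $N\succ B^r$ in each of the following cases:*

*1) $r\geq3$ and $[N]-r\in\mathcal S$;*

*2) $r\geq4$ and $[N]\in\mathcal G$.*

**Proof.** In case 1), apply 4.2 with $\varepsilon=r-[N]$. The module $N'$ obtained is free by 0.1.2.

In case 2), let $\mathcal M$ be the set of $\xi\in K_0(B)$ with the following property: for every projective module $P$ of rank $r$ there is $P'$ with $P\succ P'$ and $[P']=[P]+\xi$. This set is stable under addition, and it contains $\mathcal S$ by 4.2.

Let $L$ be invertible and let $y=[L]$. By 0.1.1 applied to $P\otimes L^\vee$, the module $L$ is a summand of every $P$ of rank $r$. So $\mathcal M$ contains $y^m-y$ for all $m\geq1$, by 1.2. In the same way it contains $y^{-m}-y^{-1}$. The sum of these two classes is
$$(y^m+y^{-m}-2)-(y+y^{-1}-2),$$
which lies in the group $\mathcal S$. Hence $\mathcal M$ also contains $-(y^m-y)$.

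The relation $(y-1)^4=0$ can be written
$$y-1=6(y^2-y)-4(y^3-y)+(y^4-y).$$
It shows that $\pm(y-1)\in\mathcal M$. Thus $\mathcal M$ contains every element of $\mathcal G$ of rank zero, and in particular $r-[N]$. We conclude by 0.1.2. ∎

## 5. Application to subvarieties of affine space

Let $X=V(I)\subset\mathbf A^n_k$ be a local complete intersection of dimension $\leq3$ and codimension $r\geq3$. Put $R=k[T_1,\dots,T_n]$ and $A=R/\sqrt I$. The $I$-adic completion $B$ of $R$ is admissible, and we denote by $N$ the projective $B$-module lifting $N_X$. By 1.3 and 0.3:

$(*)$ *If $N\succ B^r$, then $X$ is a set-theoretic complete intersection.*

*a) The zero-cycle $z(X)$.*

Let $L=(\det N)^\vee$, let $c_i=c_i(N_X)$, and put
$$\xi=[N]+[L^{\otimes2}]-[L],\qquad z(X)=c_3-c_1c_2-2c_1^3.$$

**Lemma 5.1.** *The class $z(X)$ lies in $Z_0(A)$. If it is zero, then $\xi-r\in\mathcal S$.*

**Proof.** The total Chern class of $\xi$ is
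$$(1+c_1+c_2+c_3)\,\frac{1-2c_1}{1-c_1}=(1+c_1+c_2+c_3)(1-c_1-c_1^2-c_1^3),$$
so $c_3(\xi)=z(X)$. By 0.1.1 we have $\xi=[P]+r-3$ for a projective $A$-module $P$ of rank $3$, and $\det P$ is trivial. By 0.2, $z(X)=c_3(P)$ lies in $Z_0(A)$. If it is zero, then $P\simeq E\oplus A$, and $E$ is a symplectic plane. ∎

**Theorem 5.2.** *Let $X\subset\mathbf A^n_k$ be a local complete intersection of dimension $\leq3$ and codimension $\geq3$. If $z(X)=0$, then $X$ is a set-theoretic complete intersection.*

**Proof.** If $r\geq4$, Lemma 5.1 shows that $[N]\in\mathcal G$, and we apply 4.3.2 and $(*)$.

If $r=3$, we have $c_3=0$ by 0.4. Hence
$$c_3(N_X\otimes\det N_X)=c_3+c_1c_2+2c_1^3=-z(X)=0.$$
By 0.2 the module $N_X\otimes\det N_X$ has a unimodular element, which lifts to $N\otimes L^\vee$. So $N\simeq L\oplus M$, and $N\succ L^{\otimes2}\oplus M$ by 1.2. The last module has class $\xi$. By 5.1 and 4.3.1 we have $L^{\otimes2}\oplus M\succ B^3$, and we conclude by $(*)$. ∎

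**Corollary 5.3.** *The following are set-theoretic complete intersections:*

*1) every local complete intersection surface in $\mathbf A^n_k$, $n\geq5$;*

*2) every local complete intersection threefold in $\mathbf A^6_k$ whose canonical sheaf is torsion;*

*3) every local complete intersection threefold in $\mathbf A^n_k$, $n\geq6$, with $Z_0(A)=0$, and in particular every smooth uniruled one.*

**Proof.** In cases 1) and 3) the group $Z_0(A)$ is zero, hence so is $z(X)$.

In case 2) we have $c_3=0$ by 0.4. The class $c_1$ is torsion, since $\det N_X$ is the restriction of the canonical sheaf. So $z(X)$ is a torsion element of $Z_0(A)$, and it vanishes by 0.2.

Finally, let $X$ be smooth and uniruled. Every point of $X$ lies on a rational curve of a projective closure of $X$. The intersection of this curve with $X$ is affine, so its normalization is a proper open subset of $\mathbf P^1$, on which every point is a principal divisor. Thus $CH_0(X)=0$, and so $Z_0(A)=0$. ∎

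*b) Codimension at least four.*

**Theorem 5.4.** *Let $X\subset\mathbf A^n_k$, $n\geq7$, be a local complete intersection threefold such that $[N_X]\in\mathcal G$. Then $X$ is a set-theoretic complete intersection.*

**Proof.** This follows from 4.3.2 and $(*)$. ∎

**Examples 5.5.** If $X$ is smooth, then $[N_X]=n-[T_X]$, so the hypothesis does not depend on the embedding. It holds in the following cases, whatever the size of $CH_0(X)$.

1) $X$ is an affine open subset of a smooth complete intersection of hypersurfaces in a smooth toric variety or in an abelian variety. Indeed $[T_X]$ is then a combination of line bundles.

2) $X$ is the product of a smooth affine surface $Y$ and a smooth affine curve. Indeed, by 0.1.1 on $Y$, the class $[T_Y]-[\det T_Y]+1$ is that of a symplectic plane.

*c) What remains open.*

**Remarks 5.6.**

1) Our method says nothing in codimension $2$, that is, for surfaces in $\mathbf A^4$ and threefolds in $\mathbf A^5$ (cf. 3.2.2). Nor have we treated dimension $\geq4$.

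2) Among threefolds of codimension $\geq3$, we leave open those of $\mathbf A^6$ with $z(X)\neq0$, and those of $\mathbf A^n$, $n\geq7$, with $[N_X]\notin\mathcal G$. These are limits of the method. We do not claim that $z(X)$ obstructs the existence of $r$ equations.

3) The conjectures of Bloch and Beilinson predict that $CH_0(X)=0$ for every smooth affine threefold over $\overline{\mathbf Q}$. By 5.3.3 they would imply a positive answer to Murthy's question for all smooth threefolds of $\mathbf A^n_{\overline{\mathbf Q}}$, $n\geq6$.

## Bibliography

[Ad] Adams J. F., On the groups $J(X)$, I, Topology 2, 1963, 181–195.

[Ba] Bass H., Algebraic K-theory, Benjamin, 1968.

[BMS] Bloch S., Murthy M. P. and Szpiro L., Zero cycles and the number of generators of an ideal, Mém. Soc. Math. France 38, 1989, 51–74.

[Bo1] Boratyński M., A note on set-theoretic complete intersection ideals, J. Algebra 54, 1978, 1–5.

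[Bo2] Boratyński M., On a conormal module of smooth set theoretic complete intersections, Trans. Amer. Math. Soc. 296, 1986, 291–300.

[D] Das M. K., On a conjecture of Murthy, Adv. Math. 331, 2018, 326–338.

[F] Ferrand D., Courbes gauches et fibrés de rang 2, C. R. Acad. Sci. Paris 281, 1975, A345–A347.

[FL] Fulton W. and Lang S., Riemann–Roch algebra, Grundlehren 277, Springer, 1985.

[Kn] Kneser M., Composition of binary quadratic forms, J. Number Theory 15, 1982, 406–413.

[Kr] Krishna A., Murthy's conjecture on 0-cycles, Invent. Math. 217, 2019, 549–602.

[Le] Levine M., Riemann–Roch for 0-cycles on a singular variety, arXiv:2609.32599.

[Ly] Lyubeznik G., The number of defining equations of affine algebraic sets, Amer. J. Math. 114, 1992, 413–463.

[MK] Mohan Kumar N., On two conjectures about polynomial rings, Invent. Math. 46, 1978, 225–236.

[Mu1] Murthy M. P., Complete intersections, in Conference on Commutative Algebra 1975, Queen's Papers in Pure and Applied Math. 42, 196–211.

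[Mu2] Murthy M. P., Zero cycles and projective modules, Ann. of Math. 140, 1994, 405–434.

[MZ] Mandal L. and Zinna Md. A., On set-theoretic complete intersections for smooth curves in three-dimensional affine schemes, arXiv:2511.07589.

[Sc] Schwarzenberger R. L. E., Vector bundles on the projective plane, Proc. London Math. Soc. 11, 1961, 623–640.

[Su] Suslin A. A., A cancellation theorem for projective modules over algebras, Dokl. Akad. Nauk SSSR 236, 1977, 808–811.

[Sz] Szpiro L., Lectures on equations defining space curves, Tata Institute of Fundamental Research, 1979.
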